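\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Counting Ricci flow neckpinches]{An a priori bound for the number of Ricci flow neckpinches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\setlength{\parskip}{1ex plus 1ex}

\section{Introduction}

\subsection{Antecedents}

Ricci flow takes a closed three-manifold apart by pinching necks and discarding the pieces that become round. It is natural to ask how many such events there are, and whether their number can be estimated from the initial metric alone.

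For rotationally symmetric metrics, much is known. Angenent and Knopf constructed neckpinches on spheres in \cite{AK1}, where they used the Sturmian theorem to show that the number of necks cannot increase. In \cite{AK2}, they found the precise profile of these singularities, showed that the pinching occurs on a single sphere, and gave formal evidence that the same picture holds without symmetry. Degenerate neckpinches of every order were constructed in \cite{AIK}. A general metric, however, has no radius function to which the Sturmian theorem applies.

Perelman \cite{P2} counts the surgeries in a bounded time interval by the volume that each one removes, and Bamler \cite{Ba} proved that sufficiently precise surgeries eventually stop. Perelman's count diverges as the surgery scale tends to zero. In that limit one obtains the \emph{singular Ricci flow} of Kleiner and Lott \cite{KL1}, which Bamler and Kleiner \cite{BK} proved to be unique. Its singular times form a set of Minkowski dimension at most $1/2$ \cite{KL2}. Building on \cite{FL}, Y.~Li \cite{L} recently showed that this set has zero $1/2$-dimensional measure, and conjectured that it is finite. These are the best estimates that we know of in the literature. For mean curvature flow, finiteness results for generic or individual solutions can be found in the recent preprints \cite{DHS, X1, X2}.

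An a priori bound requires more than finiteness for each solution. A degenerate singularity may split when the initial metric is perturbed, and the fragments may split again at arbitrarily small scales. We shall see that the number of singular times can in fact be unbounded on a compact set of initial metrics. Our main result is that an a priori bound nevertheless holds, with no assumption of symmetry or genericity, once two connected summands are excluded.

\subsection{Overview}

A metric is \emph{normalized} if the eigenvalues of its curvature operator lie in $[-1,1]$ and its unit balls have at least half the Euclidean volume. Any metric on a closed manifold can be normalized by scaling. We write $\cM$ for the singular Ricci flow that starts at such a metric, $\cM_t$ for its time slices, and $R$ for the scalar curvature. A time $t>0$ is \emph{singular} if $R$ is unbounded on $\cM_{[t',t]}$ for every $t'<t$. Extinction times of components are thus included.

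\medskip
\noindent\textbf{The bound. }In Section \ref{Bound}, we prove

\begin{theorem}\label{Main}
For every $T<\infty$ there is a constant $C(T)$ with the following property. Let $M$ be a closed, connected, orientable three-manifold that has neither $S^2\times S^1$ nor $\RP^3\#\RP^3$ as a connected summand. Let $g_0$ be any normalized metric on $M$, and let $V$ be its volume. Then the singular Ricci flow starting at $g_0$ has at most
\[
e^{C(T)V}
\]
singular times in $[0,T]$.
\end{theorem}

The two excluded summands are the closed orientable manifolds with $S^2\times\R$ geometry. In particular, the theorem covers every orientable irreducible manifold.

Rouch\'e's theorem takes the place of the Sturmian theorem in the proof. We show that the metric of a neck extends holomorphically in the axial variable, to a region whose width is comparable to the \emph{length} of the neck. Let $v$ be the relative deviation of the squared radius from that of the shrinking cylinder. There are then two main steps.

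The first is a count. If $v$ is large compared with the errors in its evolution equation, then the number of neckpinches that will ever develop near the middle of the neck is at most the number of nearby complex zeros of $v'$ (Proposition \ref{Count}).

The second is a quantitative unique continuation estimate. If $v$ fails to become large during $N$ units of logarithmic time, then the neck belongs to a tube of length at least a multiple of $\log N$ (Proposition \ref{Dichotomy} and Lemma \ref{Spread}). Here the modes that break rotational symmetry act on $v$ as a source, which may hide the signal. We remove their effect by comparing the flow with a model that has the same asymmetric initial data but keeps shrinking uniformly along its whole length. The volume bounds the length of any tube that does not close up, and so it bounds $N$.

Several ingredients are borrowed. The spectrum of the linearization at the cylinder was computed in \cite[\S3]{AK2}. The local harmonic map gauge follows \cite{BK}; its affine and conformal modes on a cylinder are analyzed by Bamler and Lai \cite{BL}. Holomorphic extensions are obtained by Angenent's parameter trick \cite{A}. Trading a little analyticity for exponential accuracy is an idea familiar from Neishtadt's averaging theorem \cite{N}. Counting zeros through complexification and doubling estimates goes back to Donnelly and Fefferman \cite{DF}. A discrete doubling index related to ours is used for mean curvature flow in \cite{SWX}.

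\medskip
\noindent\textbf{Failure of the bound. }In Section \ref{Failure}, we show that some topological hypothesis is necessary.

\begin{theorem}\label{Example}
Let $g_0$ be the product of a round $S^2$ of radius $\sqrt2$ with a circle of length $2\pi$. For every $k$, there are metrics arbitrarily close to $g_0$ in $C^\infty$ whose flows have at least $k$ singular times in $[0,2]$.
\end{theorem}

We do not know whether the exponential dependence on $V$ is optimal. Our constant $C(T)$ depends on Perelman's canonical neighborhood scale and is not explicit.

\subsection{Families of initial data}

Topological applications of the flow, such as \cite{BK2}, evolve whole families of metrics at once. For these, Theorem \ref{Main} has the following consequence.

\begin{corollary}
Let $M$ be as in Theorem \ref{Main}. Then the number of singular times in $[0,T]$ is bounded on every $C^2$-compact set of smooth initial metrics. If $\pi_1(M)$ is finite and $g_0$ is normalized, the number of singular times in $[0,\infty)$ is bounded in terms of $V$ alone.
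\end{corollary}

\begin{proof}
A single rescaling normalizes all members of a compact set, which proves the first claim. By Cheeger's finiteness theorem, a normalized manifold of volume at most $V$ is uniformly bi-Lipschitz to one of finitely many. If $\pi_1(M)$ is finite, the extinction estimate of \cite{P3, CM} therefore gives a time $T(V)$ by which all flows with surgery have vanished. The same is then true of their limit.
\end{proof}

\section{The a priori bound}\label{Bound}

\subsection{Properties of singular Ricci flows}

A singular Ricci flow is a smooth spacetime with a time function and a time vector field, whose integral curves are called \emph{worldlines}. We fix $T$ and consider only times $t\le T+1$. We shall use the following known facts.

\begin{enumerate}
\item[(S1)] $R$ is bounded below and proper on $\cM_{[0,T+1]}$. The curvature is universally bounded on a universal initial time interval. The Hamilton--Ivey estimate holds, and $\operatorname{Vol}\cM_t\le C(T)V$ \cite{KL1}.

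\item[(S2)] If $p_i$ are points of such flows and $R(p_i)\to\infty$, then the flows rescaled by $R(p_i)$ subconverge smoothly, up to the time of $p_i$, to a $\kappa$-solution. In particular, $|\pd_tR^{-1}|+|\nabla R^{-1/2}|\le C$ where $R$ is large. (See \cite{P2, KL1}. By uniqueness \cite{BK}, the canonical neighborhood parameter may be taken as small as one likes.)

\item[(S3)] Almost every slice is compact \cite{KL2}. In each component of each slice, all but finitely many points have worldlines that reach time $0$ \cite{KL1}.

\item[(S4)] The flow is a limit of flows with surgery \cite{KL1, BK}. Hence every compact connected domain in a slice embeds in $S^3$ or in a connected summand of $M$.

\item[(S5)] A compact $\kappa$-solution has positive sectional curvature \cite{P2}, and so becomes round \cite{H}. A noncompact orientable one is the Bryant soliton, the shrinking cylinder, or the $\mathbb Z_2$ quotient of the cylinder \cite{Br}.
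\end{enumerate}

It suffices to prove Theorem \ref{Main} when $M$ has no $\RP^3$ summand. Indeed, $M'\#\RP^3$ is doubly covered by the sum of two copies of $M'$, and the lifted metric is normalized. By uniqueness, the deck involution extends to the flow on the cover. It preserves orientation, so a fixed point would lie on a fixed geodesic, and (S3) would then give a fixed point at time $0$. The action is therefore free. Blow-up limits of the quotient are $\kappa$-solutions or their free $\mathbb Z_2$ quotients, so the quotient is the singular Ricci flow of $M$. The two flows have the same singular times.

From now on, $M$ has no $\RP^3$ summand. By (S4), the quotient cylinder does not occur in (S2). The absence of $S^2\times S^1$ will be used only in \S\ref{End}.

\subsection{Necks and pinching worldlines}

A point $p$ is the \emph{center of an $\eps$-neck} if its slice, rescaled by $R(p)$, is $\eps$-close in $C^{[1/\eps]}$ to the cylinder of scalar curvature $1$ on a ball of radius $1/\eps$ around $p$. Part (b) of the next lemma is a variant of the neck stability theorem of \cite{KL1}.

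\begin{lemma}\label{Necks}
(a) If $p_i$ is the center of an $\eps_i$-neck, $\eps_i\to0$, and $R(p_i)\to\infty$, then the rescaled flows converge to the shrinking cylinder on its whole lifespan $(-\infty,1)$.

(b) For every small $\eps>0$ there is $\eps'=\eps'(\eps,T)>0$ with the following property. The worldline of the center of an $\eps'$-neck extends backward for as long as $R\ge1/\eps'$. During that time it consists of centers of $\eps$-necks at which $|\pd_tR^{-1}+1|\le\eps$.
\end{lemma}

\begin{proof}
(a) Convergence up to time $0$ follows from (S2) and (S5). If it holds up to time $t<1$, the bound on $\pd_tR^{-1}$ and (S1) extend the limit by a fixed fraction of $1-t$. By (S2), the extension is a $\kappa$-solution, so it is again the cylinder.

(b) Since $\pd_tR=\Delta R+2|\operatorname{Rc}|^2$, the last inequality follows from the rest of the statement for a smaller $\eps$. Suppose the claim fails for centers $p_i$ of $\eps_i$-necks, with $\eps_i\to0$. Going backward from $p_i$, let $q_i$ be the first point that is not the center of an $\eps$-neck. Then $R(q_i)\to\infty$, and $\pd_tR^{-1}$ is close to $-1$ between $q_i$ and $p_i$.

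If $R(p_i)/R(q_i)$ stays bounded, part (a) shows that the necks at $q_i$ become arbitrarily good, a contradiction. Otherwise, rescale by $R(q_i)$ and apply (S2) at later and later points of the worldline. The limit is a $\kappa$-solution with a worldline of centers of $2\eps$-necks along which $R$ blows up in finite time. By (S5) it is the cylinder, and we reach the same contradiction.
\end{proof}

A worldline $\gamma$ ending at time $\omega_\gamma\le T$ is \emph{pinching} if $R(\gamma(t))\to\infty$ and $\gamma(t)$ is the center of an $o(1)$-neck as $t\nearrow\omega_\gamma$. Two pinching worldlines are \emph{distinct} if they end at different times, or if
\[
\frac{d_t(\gamma(t),\gamma'(t))}{\sqrt{\omega_\gamma-t}}\to\infty\qquad\text{as }t\nearrow\omega_\gamma=\omega_{\gamma'}.
\]
The \emph{number of neckpinches} is the supremum of the sizes of pairwise distinct families.

We shall later fix a small universal $\eps$, and then a small $s_*=s_*(\eps,T)$. A point at time $t$ is called \emph{cylindrical for $\omega$} if it is the center of an $\eps$-neck and
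\[
0<\omega-t\le s_*,\qquad |(\omega-t)R-1|\le\eps .
\]
A pinching worldline is \emph{late} at time $t$ if $0<\omega_\gamma-t\le s_*$. By Lemma \ref{Necks}(b), we can choose $s_*$ so that $\gamma(t)$ exists and is cylindrical for $\omega_\gamma$ at all such times.

\subsection{From neckpinches to singular times}

\begin{lemma}\label{Times}
If the number of neckpinches is $k<\infty$, there are at most $3k+1$ singular times in $[0,T]$.
\end{lemma}

\begin{proof}
Let $X$ be a compact component of a slice, which evolves smoothly until it becomes singular at a time $t_1\le T$. If some blow-up limit is compact, $X$ becomes round and vanishes at $t_1$. Suppose instead that all are noncompact. By (S2), $R$ extends continuously to time $t_1$ with values in $(-\infty,\infty]$. Let $\Sigma\subset X$ be the compact set where it is infinite.

Every component of $\Sigma$ contains a pinching worldline. To see this, let $x\in\Sigma$. The blow-up limits along $x$ contain arbitrarily good necks. So there are centers $x_i$ of $o(1)$-necks, at times tending to $t_1$, which are joined to $x$ by paths on which $\min R\to\infty$. A subsequence of these paths converges to a connected subset of $\Sigma$. By Lemma \ref{Necks}(b), the worldline of $\lim x_i$ is pinching. The same argument with short paths shows that pinching worldlines in different components of $\Sigma$ are distinct.

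Each component $\Sigma_0$ of $\Sigma$ meets the closures of at most two components of $X\setminus\Sigma$. Otherwise, choose a point in each of three of them. At times close to $t_1$, the set $\Sigma_0$ lies inside a tube or capped tube that misses these points and is bounded by at most two spheres in $X\setminus\Sigma$; see \cite[\S3]{P2} or \cite[\S67]{KL0}. Each of the three components must contain one of these spheres, which is impossible. Thus $X$ leaves behind at most twice as many components as it has neckpinches at time $t_1$.

Now let $t_0<t_1$ be consecutive among $0$, $T$, and the end times of pinching worldlines. By (S3) and the above, all slices strictly between them are compact, and their components can change only by vanishing. A path in $\cM_{t_0}$ survives for a short time, so (S3) also shows that these slices have no more components than $\cM_{t_0}$. Hence at most $1+2k$ components ever vanish, and there are at most $k$ other singular times.
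\end{proof}

\subsection{The translation invariant equation}

Let $Y=\R\times S^2$ have coordinates $(y,\xi)$, let $\hat g$ be the unit round metric, and put
\[
\bar g(t)=dy^2+2|t|\,\hat g\quad(-1\le t\le-1/e),\qquad \bar g=\bar g(-1).
\]
The Ricci--DeTurck flow for $\bar g(t)+h$ has the form
\begin{equation}\label{RD}
h_t=\Delta_L h+Q(h).
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian, and $Q$ is analytic in $(h,\nabla h,\nabla^2h)$, vanishes to second order at $0$, and does not depend explicitly on $y$. We allow $h$ to be complex and measure it in $C^{2+\alpha,1+\alpha/2}$, for a fixed $\alpha\in(0,1)$. By Schauder theory and the implicit function theorem, small data in $C^{2,\alpha}(Y)$ have a unique small solution, which depends holomorphically on the data.

Let $B$ be the Banach space of complex $C^{2,\alpha}$ symmetric two-tensors on $Y$ that are independent of $y$. We regard a general tensor as a $B$-valued function of $y$. If $h,\tilde h$ are small solutions on $|y|\le\ell$, where $\ell\ge2$, then
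\begin{equation}\label{Local}
\|(h-\tilde h)(0,-1/e)\|_B\le C\sup_{|y|\le\ell-1}e^{-|y|}\|(h-\tilde h)(\cdot,-1)\|_{C^{2,\alpha}([y-1,y+1]\times S^2)}+Ce^{-\ell}.
\end{equation}
To prove this, multiply $h-\tilde h$ by $1/\cosh y$, cut it off near $|y|=\ell$, and apply the linear Schauder estimate. The terms coming from $Q$ are absorbed, and the cutoff contributes $O(e^{-\ell})$.

At the final time we always multiply the metric by $e$ and the coordinate $y$ by $e^{1/2}$, which turns $\bar g(-1/e)$ into $\bar g$. Solving \eqref{RD} with data in $B$ and rescaling in this way defines a holomorphic map $F$ near $0\in B$.

Its derivative at $0$ is the exponential of the operator diagonalized in \cite[\S3]{AK2}. Let $\hat\Delta$ be the rough Laplacian of $\hat g$. On the $dy^2$ component, the mixed components, the multiples of $\hat g$, and the trace-free tensors on $S^2$, that operator acts by
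\[
\tfrac12\hat\Delta,\qquad \tfrac12\hat\Delta,\qquad \tfrac12\hat\Delta+1,\qquad \tfrac12\hat\Delta-1,
\]
respectively. So $\hat g$ has eigenvalue $1$, the tensors $dy^2$ and $\xi_i\hat g$ have eigenvalue $0$, and all other eigenvalues are at most $-1/2$. Let $B^s$ be the stable subspace and $S=DF(0)|_{B^s}$. We give $B^s$ an equivalent norm in which $\|S\|\le e^{-1/3}$.

The remaining five directions are tangent to a family of exact cylinders. For small $v$ and $c=(c_0,c')\in\R\times\R^3$, put
\[
g_{v,c}=(1+c_0)\,dy^2+2(1+v)\frac{1-c'\cdot c'}{(1-c'\cdot\xi)^2}\,\hat g.
\]
The fraction is the conformal factor of a M\"obius transformation. The identity map from $g_{v,c}$ to $\bar g$ is harmonic, so the DeTurck term vanishes, and $F(g_{v,c}-\bar g)=g_{ev,c}-\bar g$. This identity extends to complex parameters.

We use $U=g_{v,c}-\bar g+w$, with $w\in B^s$, to define holomorphic coordinates near $0\in B$. We write $U=(v,c,w)$ and $\|U\|=|v|+|c|+\|w\|$, and we take sums and differences in these coordinates. Then
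\begin{equation}\label{Fform}
F(v,c,w)=(ev,c,Sw)+\cN(v,c,w),\qquad \cN(v,c,0)=0,\quad D\cN(0)=0.
\end{equation}

\subsection{Holomorphic charts}

Let $D(z,r)$ denote a disc in $\C$. For a small universal $\rho>0$, define
\[
\Omega(d)=\bigcup_{-d<x<d}D\bigl(x,4\rho(d-|x|)\bigr).
\]
This set is convex, it contains $D(0,4\rho d)$, and $\Omega(d-\sigma)+D(0,4\rho\sigma)\subset\Omega(d)$.

A \emph{chart on $\Omega(d)$} at time $t$, with \emph{reference time} $\omega\in(t,t+2s_*]$ and \emph{depth} $n\in\R$, is an embedding $\Phi:(-d,d)\times S^2\to\cM_t$ with the following property. If $x$ is the coordinate on $(-d,d)$ and $y=e^{n/2}x$, then in the coordinates $(y,\xi)$,
\[
(\omega-t)^{-1}\Phi^*g=\bar g+U(x),
\]
where $U$ extends to a holomorphic map $\Omega(d)\to B$. Thus $e^{n/2}$ measures the ratio of the length of the neck to its radius. We abbreviate
\[
\sigma_n=e^{-n/4},\qquad\tau_n=\exp(-e^{n/10}).
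\]

The next lemma advances a chart by one unit of logarithmic time, which we call a \emph{step}.

\begin{lemma}\label{Step}
There are universal constants $\rho,\delta_1,n_0$, and for $n\ge n_0$ there are holomorphic maps $E_n$ from the ball of radius $2\delta_1$ in $H^\infty(D(0,4\rho\sigma_n);B)$ to $B$, with $E_n(0)=0$ and $\|E_n\|\le C\sigma_n$, such that the following holds if $s_*$ is small.

Given a chart of depth $n\ge n_0$ on $\Omega(d)$ with $\|U\|\le\delta_1$ and $d>2\sigma_n$, there is a chart of depth $n+1$ on $\Omega(d-\sigma_n)$, at time $\omega-(\omega-t)/e$ and with the same reference time, for which
\begin{equation}\label{Rec}
\bigl\|U^+(z)-F(U(z))-E_n(U(z+\cdot))\bigr\|\le\tau_n .
\end{equation}
Every worldline that meets the old chart in $|x|\le d-2\sigma_n$ meets the new one, and its coordinate $x$ changes by at most $e^{-n/2}$.
\end{lemma}

\begin{proof}
Rescale so that the step becomes $[-1,-1/e]$, and use the coordinate $y$. Put $A=de^{n/2}$ and $\Gamma=\sigma_ne^{n/2}=e^{n/4}$. Let $\delta_0$ be a small constant.

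\emph{The gauge.} By Cauchy's estimates, the initial metric is $C\delta_1$-close to $\bar g$ in $C^{2,\alpha}$ on $|y|\le A-\Gamma/16$. If $\delta_1$, $1/n_0$ and $s_*$ are small, then (S2) and Lemma \ref{Necks}(a) show that the region $|y|\le A-\Gamma/8$ survives the step and stays $\delta_0$-close to $\bar g(t)$. This holds in the given coordinates, because a map that is almost isometric in $C^{2,\alpha}$ is locally $C^{3,\alpha}$-close to an isometry.

Interpolate with $\bar g(t)$ near the ends to get metrics on all of $Y$. Solve the harmonic map heat flow from these metrics to $\bar g$, starting at the identity. By Schauder theory, the solution stays $C\delta_0$-close to the identity in $C^{3+\alpha,(3+\alpha)/2}$. In particular it moves points by less than $1$, which gives the claim about worldlines. Pushing forward, we get a solution $h$ of \eqref{RD} on $|y|\le A-\Gamma/6$, of norm at most $C\delta_0$, with the given initial data.

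\emph{The extension.} Cut $h$ off within distance $1$ of its ends. It then solves \eqref{RD} on $Y$ with a small source term supported there. Let $\zeta\ge0$ be a mollification, at unit scale, of $4\rho(A-\Gamma/4-|y|)_+$. Its derivatives are $O(\rho)$, and it vanishes near the support of the source. For $\mu\in D(0,1)$, replace $\pd_y$ by $(1+\mu\zeta')^{-1}\pd_y$ in the equation, and replace the initial data by $h(y+\mu\zeta(y),-1)$. These data are small and holomorphic in $\mu$, by hypothesis.

If $\rho$ is small, the linear part of the new equation is a small perturbation of the old one. So there is a unique small solution $h_\mu$. It has norm at most $C\delta_0$ and is holomorphic in $\mu$. For real $\mu$, uniqueness gives
\[
h_\mu(y,t)=h(y+\mu\zeta(y),t).
\]
Therefore $h(\cdot,t)$ extends holomorphically to every disc $D(y,\zeta(y))$, hence to $\Omega(A-\Gamma/3)$, with the bound $C\delta_0$. By analytic continuation and Cauchy's estimates, it is a small solution of \eqref{RD} along each horizontal segment at distance at least $1$ from the boundary.

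\emph{The local map.} Let $\ell=e^{n/8}$, and let $\chi$ be a cutoff that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $u$ in the stated ball, solve \eqref{RD} on $Y$ with the initial tensor $u(e^{-n/2}y)$ multiplied by $\chi(y/\ell)$. Let $F(u(0))+E_n(u)$ be the rescaled final value at $y=0$. This defines a holomorphic map $E_n$. Near a point $y$ with $|y|\le\ell$, the data differ from $u(0)$ by $O((1+|y|)e^{-n/2}/\sigma_n)$. So \eqref{Local} gives $\|E_n\|\le C\sigma_n$.

Finally, take $u=U(z+\cdot)$, and compare the resulting solution with $h$ along the horizontal segment through $e^{n/2}z$. The initial data agree for $|y|\le\ell$, so \eqref{Local} gives \eqref{Rec}, because $Ce^{-\ell}\le\tau_n$.
\end{proof}

\begin{lemma}\label{Start}
Given $n$, the following holds if $\eps$ and then $s_*$ are small enough. Every point that is cylindrical for $\omega$ lies at $x=0$ in a chart on $\Omega(3)$, with depth $n$ and reference time $\omega$, for which $\|U\|\le e^{-n}$.
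\end{lemma}

\begin{proof}
Apply Lemma \ref{Necks}(a) and the gauge above to the step that \emph{ends} at the given point. This gives an arbitrarily small solution of \eqref{RD} on an arbitrarily long interval. Choose $\zeta$ with compact support in that interval, with derivatives $O(\rho)$, and with $\zeta\ge10e^{n/2}$ on $|y|\le10e^{n/2}$.

Repeat the extension argument with the substitution $y+\mu(t+1)\zeta(y)$. The initial data are now independent of $\mu$. The equation acquires a linear first order term whose coefficient is bounded in terms of $n$. Hence the holomorphic extension at the final time is bounded by $C(n)$ times the norm of the real solution. A translation puts the given point at $x=0$.
\end{proof}

\subsection{Tame charts}

Fix a small $\delta\ll\delta_1$, and increase $n_0$ accordingly. We call $U$, or its chart, \emph{tame} at depth $n\ge n_0$ if throughout its domain
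\[
|v|\le\delta,\qquad |c|\le\delta-e^{-n/6},\qquad\|w\|\le e^{-n/5}.
\]
By \eqref{Fform}, one has $\|\cN(U)\|\le C\delta\|w\|$. So for tame $U$, \eqref{Rec} implies
\begin{equation}\label{OneStep}
|v^+-ev|\le e^{-n/5},\qquad|c^+-c|\le e^{-n/5},\qquad\|w^+\|\le e^{-(n+1)/5}.
\end{equation}
Thus \emph{$U^+$ is tame at depth $n+1$ as soon as $|v^+|\le\delta$.} If tameness persists from depth $j$ to depth $N$, the first inequality can be read backward, giving
\begin{equation}\label{Back}
|v_j|\le e^{j-N}|v_N|+e^{-j/5}.
\end{equation}
At real points of a tame chart with $|x|\le d-\sigma_n$, the $y$-derivatives of $U$ are $O(\sigma_n)$. Therefore
\begin{equation}\label{Curv}
(\omega-t)R=\frac1{1+v(x)}+O(e^{-n/5}).
\end{equation}

\subsection{Comparison with a uniformly shrinking orbit}

A \emph{$\tau$-orbit} is a sequence of holomorphic maps $U_j:\Omega(d_j)\to B$, for $j=n,n+1,\dots,N$, with $d_{j+1}=d_j-\sigma_j$, which satisfies \eqref{Rec} with error at most $\tau$ at each step. Successive charts starting at depth $n$ form a $\tau_n$-orbit. A $0$-orbit is determined by its first term, and need not come from a Ricci flow.

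\begin{lemma}\label{Compare}
Let $U_j$ and $\tilde U_j$ be $\tau$-orbits on the same domains that are tame for $n\le j<N$. Suppose $\|U_n-\tilde U_n-(Z,0,0)\|\le\tau$. Then for $z\in\Omega(d_N)$,
\[
\bigl|e^{n-N}(v_N-\tilde v_N)(z)-Z(z)\bigr|\le Ce^{-n/5}\sup_{D(z,4\rho(d_n-d_N))}|Z|+C\tau .
\]
\end{lemma}

\begin{proof}
Write $\Delta_j=U_j-\tilde U_j=(\Delta v_j,\Delta c_j,\Delta w_j)$. By Cauchy's estimate, $E_j$ has Lipschitz constant $C\sigma_j$ on tame maps. With \eqref{Fform}, this gives
\begin{align*}
\Delta_{j+1}(z)={}&(e\Delta v_j,\Delta c_j,S\Delta w_j)(z)+O\bigl(\delta\|\Delta w_j(z)\|\bigr)\\
&+O\Bigl(e^{-j/5}\sup_{D(z,4\rho\sigma_j)}\|\Delta_j\|\Bigr)+O(\tau).
\end{align*}
Let $X_j$ be the supremum of $e^{n-j}\|\Delta_j\|$ over the closed disc of radius $4\rho(d_j-d_N)$ about $z$. Since $\|S\|+C\delta\le1$, we have
\[
X_{j+1}\le(1+Ce^{-j/5})X_j+C\tau e^{n-j}.
\]
Hence $X_j\le X:=C(\sup|Z|+\tau)$.

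The numbers $W_j=e^{n-j}\|\Delta w_j(z)\|$ satisfy $W_n\le\tau$ and $W_{j+1}\le W_j/e+Ce^{-j/5}X+C\tau e^{n-j}$. So $\sum W_j\le Ce^{-n/5}X+C\tau$. The increments of $e^{n-j}\Delta v_j(z)$ are at most $C(W_j+e^{-j/5}X+\tau e^{n-j})$, and summing them proves the lemma.
\end{proof}

The main error in Lemma \ref{Compare} is proportional to $Z$. This will allow us to detect a signal that is far smaller than $w$.

\begin{lemma}\label{Model}
Let $U_n$ be tame on $\Omega(d)$, with $d\ge1$, and let $P\le e^{n/50}$ be a positive integer. Then there is a tame $0$-orbit $\tilde U_j$, $n\le j\le n+P$, whose domains contain $\Omega(d-e^{-n/5})$, such that
\[
\tilde c_n=c_n,\qquad\tilde w_n=w_n,\qquad|\tilde v_j|\le2e^{-j/5}\quad\text{on }\Omega(d-e^{-n/5}).
\]
\end{lemma}

\begin{proof}
By induction on $N$, we construct a tame $0$-orbit on $[n,N]$, with the given $c_n$ and $w_n$, such that $|\tilde v_N|\le e^{-N/5}$. By \eqref{Back}, it then has $|\tilde v_j|\le2e^{-j/5}$ on its last domain. For $N=n$, take $\tilde v_n=0$.

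Given such an orbit, take one more step, so that $|\tilde v_{N+1}|\le4e^{-N/5}$. Restrict the first term to the domain of $\tilde v_{N+1}$, subtract $e^{n-N-1}\tilde v_{N+1}$ from its $v$ component, and start again. Apply Lemma \ref{Compare} successively at $j=n+1,\dots,N+1$. It shows that the new orbit has $|v_j|\le2e^{-j/5}+8e^{-N/5}\le\delta$ for $j\le N$, so that it is tame. It also shows that
\[
|v_{N+1}|\le Ce^{-n/5}e^{-N/5}\le e^{-(N+1)/5}.
\]
Each round reduces $d$ by at most $\sum_{j\ge n}\sigma_j\le Ce^{-n/4}$. The total loss is less than $e^{-n/5}$.
\end{proof}

\subsection{Zooming in on a neckpinch}

The remaining constants are chosen in the order
\[
\theta,\quad\varsigma,\quad n_1,\quad b,\quad H,\quad\beta,\quad K,\quad n_2,\quad\eps,\quad s_*.
\]
Of these, $n_1,H,K,n_2$ are large integers, and the others are small. Only $s_*$ depends on $T$. Until \S\ref{End}, a constant written $C$ or implied by $O(\cdot)$ is independent of all of them.

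The zoom factor is $\theta$, and we put $\lambda=\log(1/\theta)$. By Beurling's projection theorem and the two-constants theorem \cite{Ra}, there is $\varsigma=\varsigma(\theta)\in(0,1)$ with the following property.
\begin{enumerate}
\item[(TC)] If $f$ is holomorphic with $|f|\le1$ on $D(0,3\rho)$, and $|f|\le\eta$ on a connected subset of $\overline{D}(0,2\rho)$ of diameter at least $\theta^2\rho$, then $|f|\le\eta^\varsigma$ on $D(0,2\rho)$.
\end{enumerate}
For a tame chart on $\Omega(1)$, this applies to both $v$ and $v'$.

\begin{lemma}\label{Shallow}
Suppose a tame chart on $\Omega(1)$ has depth $n\in[n_1,n_2]$ and contains, in $|x|\le\rho$, a point that is cylindrical for its reference time. Then $|v|\le\theta^{10}\delta$ on $D(0,2\rho)$.
\end{lemma}

\begin{proof}
If $\eps\ll e^{-n_2}$, the region $|x|\le\rho$ lies in the $\eps$-neck about that point. By \eqref{Curv}, $|v|\le Ce^{-n_1/5}$ on $[-\rho,\rho]$. Now apply (TC) and take $n_1$ large.
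\end{proof}

Let a late pinching worldline $\gamma$ meet a tame chart on $\Omega(1)$ at a point with coordinate $x_\gamma\in[-\rho,\rho]$. Define $u$ and $\hat v$ by
\[
1+u=\frac{\omega_\gamma-t}{\omega-t},\qquad\hat v(z)=\frac{v(x_\gamma+\theta z)-u}{1+u}\quad(z\in\Omega(2)).
\]
If the depth is at least $n_1$, then \eqref{Curv} gives $|v(x_\gamma)-u|\le C(\eps+e^{-n/5})\le\theta\delta$.

\begin{lemma}\label{Zoom}
Suppose that $n\ge n_1$, and that $L\ge0$ is an integer with
\[
e^L\bigl(\sup|\hat v|+e^{-n/6}\bigr)\le\delta.
\]
Then there is a tame chart on $\Omega(1)$ at time $\omega_\gamma-e^{-L}(\omega_\gamma-t)$, with reference time $\omega_\gamma$, whose depth $n^+$ and function $v^+$ satisfy
\[
|n^+-(n+L-2\lambda)|\le1,\qquad|e^{-L}v^+-\hat v|\le e^{-n/6}.
\]
A worldline with old coordinate $x$, where $|x-x_\gamma|\le\theta/2$, has a new coordinate $x^+$ with $|x_\gamma+\theta x^+-x|\le Ce^{-n/2}$.
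\end{lemma}

\begin{proof}
Change the reference time to $\omega_\gamma$ and the axial coordinate to $(x-x_\gamma)/\theta$. Compose with the M\"obius transformation that undoes $c'(x_\gamma)$, and scale $y$ so that the new $c_0$ vanishes at the center to leading order. The new depth $n'$ is then within $1$ of $n-2\lambda$.

These changes act on $B$ by an affine map with bounded linear part, which preserves the family $g_{v,c}$. The oscillation of $c$ on $x_\gamma+\theta\,\Omega(2)$ is $O(\theta\delta)$. So on $\Omega(2)$ the new components are
\[
\hat v+O(e^{-n/5}),\qquad O(\theta\delta+e^{-n/5}),\qquad O(e^{-n/5}).
\]
If $\theta$ is small and $n_1$ is large, this chart is tame at depth $n'$. Now take $L$ steps. By \eqref{OneStep}, after $i$ steps $e^{-i}v$ differs from $\hat v$ by at most $C\theta^{-1}e^{-n/5}\le e^{-n/6}$. Hence all these charts are tame. The displacements of a worldline form a geometric series.
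\end{proof}

\subsection{Neckpinches occur at approximate critical points}

\begin{lemma}\label{Critical}
There is $b\in(0,1/12]$ such that whenever a late pinching worldline meets a tame chart on $\Omega(1)$ of depth $n\ge n_1+3\lambda$ in $|x|\le\rho$, one has
\[
\mu:=|v(x_\gamma)-u|+|v'(x_\gamma)|\le e^{-bn}.
\]
\end{lemma}

\begin{proof}
Choose $b$ so that $e^{-b(n_1+3\lambda)}\ge\delta/25$. We show that
\begin{equation}\label{Big}
\mu\ge\min\{e^{-bn},\delta/25\}
\end{equation}
leads to a contradiction. Put $\nu=|\hat v(0)|+|\hat v'(0)|$. Then
\[
\theta\mu/2\le\nu\le C\theta\delta,\qquad\sup|\hat v|\le2\nu+C\theta^2\delta.
\]
Let $L$ be the largest integer with $L\le3\lambda/2$ and $e^L\nu\le\delta/4$. Lemma \ref{Zoom} applies. Since $\nu\gg e^{-n/6}$, the new chart satisfies
\[
\mu^+\ge\tfrac12e^L\nu\ge\min\{\theta^{-1/3}\mu,\ \delta/25\},\qquad n-3\lambda\le n^+\le n-\lambda/3 .
\]
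So \eqref{Big} persists while the depth decreases. After finitely many repetitions, the depth lies in $[n_1,n_1+3\lambda)$, the reference time is $\omega_\gamma$, and $\mu\ge\delta/25$. This contradicts Lemma \ref{Shallow}.
\end{proof}

\subsection{Traps}

Consider a tame chart on $\Omega(1)$ and a late pinching worldline with $|x_\gamma|\le\rho/2$. Let $\|v'\|_{\gamma,r}$ be the $L^2$ mean of $v'$ over the circle of radius $r$ about $x_\gamma$. Its logarithm is a convex increasing function of $\log r$. Define
\[
a_\gamma=\log\frac{\delta}{\|v'\|_{\gamma,\rho}},\qquad
D_\gamma=\frac1\lambda\log\frac{\|v'\|_{\gamma,\rho}}{\|v'\|_{\gamma,\theta\rho}},
\]
and note that $a_\gamma\ge-C$. We say that the chart \emph{traps} $\gamma$ if there is an integer $m\ge1$ such that
\begin{equation}\label{Trap}
a_\gamma\le\lambda(m+1),\qquad D_\gamma\le m+\tfrac12,\qquad n+a_\gamma\ge H\lambda m .
\end{equation}
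In that case $n\ge(H-2)\lambda m$, and convexity gives $\|v'\|_{\gamma,\theta^2\rho}\ge\delta e^{-3\lambda(m+1)}$. We fix $H$ so large that these imply
\begin{equation}\label{Signal}
n\ge n_1+3\lambda,\qquad(2e^{-bn})^\varsigma\le\theta^{10}\|v'\|_{\gamma,\theta^2\rho}.
\end{equation}

\begin{lemma}\label{Persist}
Suppose a chart traps every member of a finite set $\cG$, and that their coordinates differ by at most $\theta^2\rho$. Then Lemma \ref{Zoom} can be applied at any one of them, with some $L\ge2\lambda-C$, so that the new chart again traps every member of $\cG$.
\end{lemma}

\begin{proof}
Form $\hat v$ at the chosen member, and let $\gamma$ be any member. Lemma \ref{Critical}, \eqref{Signal} and Cauchy's estimates give
\[
e^{-n/6}\le C^{-1}\theta\|v'\|_{\gamma,\theta\rho}\le\sup|\hat v|\le C\theta\min\{\theta\delta,\ \|v'\|_{\gamma,\rho}\}.
\]
Let $L$ be the largest integer with $e^L\sup|\hat v|\le\delta/2$. Then Lemma \ref{Zoom} applies, and $L\ge\max\{2\lambda,\lambda+a_\gamma\}-C$. In particular, $n^+\ge n-C\ge n_1$. The new coordinate of $\gamma$ is at most $2\theta\rho$ in size. By \eqref{Signal}, the errors in Lemma \ref{Zoom} are negligible, in the sense that
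\[
\|(v^+)'\|_{\gamma,r}=(1+O(\theta))\,\frac{\theta e^L}{1+u}\,\|v'\|_{\gamma,\theta r}\qquad(r=\rho,\ \theta\rho).
\]
It follows that
\begin{equation}\label{Account}
a_\gamma^+\le\lambda D_\gamma+C,\qquad n^++a_\gamma^+\ge n+a_\gamma+\lambda(D_\gamma-1)-C .
\end{equation}

Next we claim that $D_\gamma\le j+\frac12$ implies $D_\gamma^+\le j+\frac12$, for any integer $j\ge0$. Expand $v'$ about $x_\gamma$, with Taylor coefficients $f_l$, and put
\[
J_i=\theta^{-(2j+1)i}\|v'\|^2_{\gamma,\theta^i\rho}=\sum_l|f_l|^2\rho^{2l}\,\theta^{(2l-2j-1)i}.
\]
Because $2l-2j-1$ is odd, one has $J_0+J_2\ge J_1/\theta$. The hypothesis says that $J_0\le J_1$. So $J_2\ge(1/\theta-1)J_1$, and
\[
D_\gamma^+=j+\frac12-\frac1{2\lambda}\log\frac{J_2}{J_1}+O(\theta)\le j+\frac12 .
\]

If $D_\gamma>3/2$, this claim and \eqref{Account} show that \eqref{Trap} holds in the new chart with the same $m$, since $\lambda$ is large. If $D_\gamma\le3/2$, they show that $D^+_\gamma\le3/2$ and $a^+_\gamma\le2\lambda$. The last inequality and Lemma \ref{Shallow} force $n^+>n_2$. So \eqref{Trap} holds with $m=1$, provided that $n_2\ge H\lambda+C$.
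\end{proof}

\subsection{Counting zeros}

\begin{lemma}\label{Rouche}
Suppose a chart traps every member of a finite, nonempty set $\cG$ of pairwise distinct pinching worldlines. Suppose all $x_\gamma$ lie in one component $W$ of the set $\{|v'|<2e^{-bn}\}$. Then $W$ has diameter at most $\theta^2\rho$, and $v'$ has at least $|\cG|$ zeros in $W$, counted with multiplicity.
\end{lemma}

\begin{proof}
The diameter bound follows from (TC) and \eqref{Signal}. Hence $|v'|=2e^{-bn}$ on $\pd W$, and $W$ contains at least one zero, by the minimum principle.

Suppose there are fewer than $|\cG|$ zeros. Apply Lemma \ref{Persist}, and let $W'$ denote the set $W$ in the new coordinate. By Lemma \ref{Zoom} and Rouch\'e's theorem, $(v^+)'$ has as many zeros in $W'$ as $v'$ has in $W$. Because $L\ge2\lambda-C$ and $n^+\ge n-C$, we have
\[
|(v^+)'|\ge\theta e^Le^{-bn}>2e^{-bn^+}\qquad\text{on }\pd W'.
\]

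By Lemma \ref{Critical}, each $x_\gamma$ was at distance at least $C^{-1}e^{-bn}$ from $\pd W$. It has moved by only $O(e^{-n/2})$, so $x_\gamma^+\in W'$. Lemma \ref{Critical} also puts $x^+_\gamma$ in a component of $\{|(v^+)'|<2e^{-bn^+}\}$. By the last display, that component is contained in $W'$. At least one of these components must therefore contain more members of $\cG$ than zeros.

We can repeat this argument indefinitely. The resulting subsets of $\cG$ decrease, and each has at least two members. So two distinct worldlines $\gamma,\gamma'$ stay together in all the charts. In each chart, $\omega_\gamma-t$ and $\omega_{\gamma'}-t$ are both comparable to $\omega-t$, which tends to $0$. Hence $\omega_\gamma=\omega_{\gamma'}$.

Let $n(i)$ be the depth of the $i$th chart, and let $r_i=|x_\gamma-x_{\gamma'}|$ in that chart. Then
\[
r_{i+1}\ge\theta^{-1}\bigl(r_i-Ce^{-n(i)/2}\bigr),\qquad e^{-n(i+1)/2}\le Ce^{-n(i)/2}.
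\]
If $r_i\ge2Ce^{-n(i)/2}$ held once, it would persist, since $\theta$ is small, and $r_i$ would tend to infinity. Thus $r_i<2Ce^{-n(i)/2}$ for all $i$. But this says that $d_t(\gamma,\gamma')=O(\sqrt{\omega_\gamma-t})$ along a sequence of times tending to $\omega_\gamma$, contrary to distinctness.
\end{proof}

Fix $\beta=\min\{b/2,\ \varsigma/(10H)\}$. We call a tame chart on $\Omega(1)$ \emph{visible} if
\begin{equation}\label{Visible}
n\ge n_2/2\qquad\text{and}\qquad\max_{|z|\le\rho}|v|\ge e^{-\beta n}.
\end{equation}

\begin{proposition}\label{Count}
Let $\cG$ be a set of pairwise distinct, late, pinching worldlines that meet a visible chart in $|x|\le\rho/2$. Suppose the reference time is the end time of one of them. Then $|\cG|$ is at most the number of zeros of $v'$ in $D(0,\rho)$, which is at most $Cn$.
\end{proposition}

\begin{proof}
At the member whose end time is the reference time, Lemma \ref{Critical} gives $|v(x_\gamma)|\le e^{-bn}$. Hence $\max_{|z|\le\rho}|v'|\ge e^{-\beta n}$. Since $|v'|\le1$ on $D(0,3\rho)$, Jensen's formula bounds the number of zeros.

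By (TC), every $\gamma\in\cG$ has $\|v'\|_{\gamma,\theta\rho}\ge\frac12e^{-\beta n/\varsigma}$. So both $a_\gamma$ and $\lambda D_\gamma$ are at most $n/(10H)+C$. Therefore \eqref{Trap} holds with $m=[n/(2H\lambda)]$, if $n_2$ is large. By Lemma \ref{Critical}, each $x_\gamma$ lies in $\{|v'|<2e^{-bn}\}$. Apply Lemma \ref{Rouche} to each component that contains one.
\end{proof}

\subsection{Dichotomy for a neck}

It remains to find a visible chart of controlled depth. Fix $\omega\le T$, and for integers $j\ge n_2$ put
\[
t_j=\omega-s_*e^{n_2-j}.
\]
Let $p\in\cM_{t_{n_2}}$ be cylindrical for $\omega$. Lemma \ref{Start} provides a chart of depth $n_2$ centered at $p$. We now take steps from it, restricting the domain when we wish. As long as the charts are tame, \eqref{OneStep} gives $|c|\le\delta/2$. Worldlines that start within distance $3\sqrt{s_*}$ of $p$ stay in $|x|\le Ce^{-n_2/2}$.

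We call $p$ \emph{$N$-flat} if this can be done so that the charts at the times $t_j$, $n_2\le j\le N$, are all defined and tame on $\Omega(2)$.

\begin{proposition}\label{Dichotomy}
There is a universal $C_1$ such that for every integer $N\ge n_2$, one of the following holds.
\begin{enumerate}
\item[(A)] The point $p$ is $N$-flat.
\item[(B)] For some $j\le C_1N$, there is a visible chart at time $t_j$ with reference time $\omega$ and depth $j-2K\lambda$. All worldlines that start within distance $3\sqrt{s_*}$ of $p$ meet it in $|x|\le\rho/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $K\ge1+2/\beta$. We need the following consequence of Hadamard's three circles theorem. There are constants $C_0,q\ge1$, independent of $n_2$, such that if $2\le d\le3$, $0<\eta\le1$, and $|Z|\le1$ on $\Omega(d-\eta/4)$, then
\begin{equation}\label{Chain}
\sup_{\Omega(d-\eta/2)}|Z|\le\Bigl(\max_{|z|\le\theta^K\rho}|Z|\Bigr)^{\eta^q/C_0}.
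\end{equation}
Indeed, by convexity of $\Omega$, any point of the smaller domain is reached from the origin by a chain of $O(1+\log(1/\eta))$ discs, each of which costs a fixed power.

\emph{One round.} Suppose we have a tame chart at time $t_n$ on $\Omega(d)$, with $2\le d\le3$. Let $\eta\in[1/n,1]$, and put $P=\lceil2C_0\eta^{-q}n\rceil$. Since $P$ is bounded by a polynomial in $n$, Lemma \ref{Model} applies if $n_2$ is large, and $\tau_n\le e^{-3P}$. Put
\[
Z=v_n-\tilde v_n,\qquad \mathsf M(r)=\max_{|z|\le r}|Z| .
\]
Then $|Z|\le1$ on $\Omega(d-\eta/4)$. There are two cases.

First suppose that $\mathsf M(\theta^K\rho)\le e^{-P}$. By \eqref{Chain}, $|Z|\le e^{-2n}$ on $\Omega(d-\eta/2)$. Restrict the chart to that domain and take $n$ steps. Lemma \ref{Compare} shows inductively that
\[
|v_j|\le2e^{-j/5}+e^{j-n}(2e^{-2n}+C\tau_n)\le\delta\qquad(n\le j\le2n).
\]
So the charts remain tame on $\Omega(d-\eta)$ up to time $t_{2n}$.

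Now suppose that $\mathsf M(\theta^K\rho)>e^{-P}$. We show that (B) holds with $j\le n+P$. Put
\[
r=\theta^K\rho,\qquad\mu=\log\frac{\mathsf M(r/\theta)}{\mathsf M(r)},\qquad L=\max\Bigl\{0,\Bigl[\log\frac{\delta}{10\,\mathsf M(r/\theta)}\Bigr]\Bigr\}\le P .
\]
Because $\log\mathsf M$ is convex in the logarithm of the radius and $\mathsf M(\rho)\le1$, we have
\begin{equation}\label{Gain}
(K-1)\mu\le\log\frac1{\mathsf M(r/\theta)}\le L+\log\frac{30}\delta .
\end{equation}
For the same reason, the slope of $\log\mathsf M$ is at most $P$ on $[r,2r]$. Hence $\mathsf M(r+Ce^{-n/4})\le2\mathsf M(r)$.

Restrict the chart to $\Omega(2\theta^K)$, which is contained in $D(0,r/\theta)$, and take $L$ steps. By Lemma \ref{Compare} and the choice of $L$, the charts remain tame. The last one is defined on $\Omega(\theta^K)$. At a point where $|z|=r$ and $|Z(z)|=\mathsf M(r)$, the same lemma gives
\[
|v_{n+L}(z)|\ge\tfrac12e^L\mathsf M(r)-2e^{-(n+L)/5}\ge\frac\delta{60}e^{-\mu}-2e^{-(n+L)/5}.
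\]
By \eqref{Gain} and the choice of $K$, this exceeds $e^{-\beta(n+L-2K\lambda)}$ if $n_2$ is large. Finally, replace $x$ by $x/\theta^K$. This lowers the depth by $2K\lambda$, and it preserves tameness because $|c|\le\delta/2$. The resulting chart is visible. The worldlines in question meet it in $|x|\le C\theta^{-K}e^{-n_2/2}\le\rho/2$.

\emph{Iteration.} Let $I\ge0$ be the least integer with $2^In_2\ge N$. For $0\le i<I$, carry out a round with
\[
n=2^in_2,\qquad\eta=\eta_*\bigl(2^{-i/(2q)}+2^{-(I-i)/(2q)}\bigr).
\]
Here $\eta_*=\eta_*(q)$ is chosen so that these losses sum to at most $1$. Then $\eta\ge1/n$, provided that $n_2\ge1/\eta_*$. Moreover,
\[
n+P\le4C_0\eta_*^{-q}\,2^{(I-i)/2}\,2^in_2\le C_1N .
\]
If the first case occurs in every round, we obtain (A). Otherwise we obtain (B).
\end{proof}

\subsection{Propagation along a tube}

\begin{lemma}\label{Spread}
There is an integer $\Lambda=\Lambda(T)$ such that for every $N\ge n_2$, if $p$ is $\Lambda N$-flat, then every point $p'$ within distance $\sqrt{s_*}$ of $p$ is cylindrical for $\omega$ and is $N$-flat.
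\end{lemma}

\begin{proof}
By \eqref{Back}, the charts centered at $p$ have $|v_j|\le2e^{-j/5}$ for $j\le\Lambda N/2$. So \eqref{Curv} gives
\begin{equation}\label{Flat}
(\omega-t_j)R=1+O(e^{-j/5})\qquad\text{on }|x|\le1,\quad n_2\le j\le\Lambda N/2 .
\end{equation}
The worldline of $p'$ stays near the middle of these charts. At $j=[\Lambda N/2]$, the rescaled metric around it is $O(e^{-j/5})$-close in $C^{2,\alpha}$ to an exact cylinder, over a length that tends to infinity with $\Lambda$. By (S2), we can make this neck as good as we like by taking $\Lambda$ large. Apply Lemma \ref{Necks}(b) with $\eps/4$ in place of $\eps$, and integrate $\pd_tR^{-1}$. If $2s_*<\eps'$, it follows that $p'$ is cylindrical for $\omega$.

Now apply Proposition \ref{Dichotomy} to $p'$, and take $\Lambda\ge2C_1$. Suppose that (B) holds, with a chart of depth $n=j-2K\lambda$. This chart is shorter by the factor $\theta^K$ than the chart centered at $p$ at the same time, and it contains the worldline of $p'$. So it lies in the region where \eqref{Flat} holds. By \eqref{Curv}, its function $v$ is $O(e^{-n/5})$ on $[-\rho,\rho]$. Then (TC) gives $|v|\le Ce^{-\varsigma n/5}$ on $D(0,2\rho)$. Because $\beta\le\varsigma/10$, this contradicts \eqref{Visible}.
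\end{proof}

\subsection{Proof of the bound}\label{End}

Constants may now depend on $T$. Let $\gamma$ be a pinching worldline, and put $\omega=\omega_\gamma$ and $p=\gamma(\omega-s_*)$. Suppose that $p$ is $\Lambda^in_2$-flat. By Lemma \ref{Spread} and induction, every point at distance less than $i\sqrt{s_*}$ from $p$ is cylindrical for $\omega$.

A ball of radius $\sqrt{s_*}$ about such a point has volume at least $C^{-1}s_*^{3/2}$, while the slice has volume at most $CV$. So if $i\ge CV$, these points exhaust a component of the slice. That component is compact by (S1), and it consists of centers of $\eps$-necks. It is therefore an orientable $S^2$-bundle over a circle \cite[Appendix]{MT}. By (S4), $S^2\times S^1$ is then a connected summand of $M$, contrary to hypothesis.

Normalization gives $V\ge2\pi/3$. We conclude that there is an integer
\[
N\le e^{CV},
\]
independent of $\gamma$, such that $p$ is not $N$-flat. So alternative (B) of Proposition \ref{Dichotomy} holds at $p$.

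Now take any finite family of pairwise distinct pinching worldlines. Divide $[0,T]$ into intervals of length at most $s_*/4$, and consider the members that end in one such interval $[t',t'']$. At time $t''-s_*$, all of them are late and lie on necks of radius comparable to $\sqrt{s_*}$. By the volume bound, they can be divided into at most $CV$ groups, each lying in a ball of radius $\sqrt{s_*}$.

In each group, let $\gamma$ be a member with the largest end time. At time $\omega_\gamma-s_*$, all members of the group are late and lie within distance $3\sqrt{s_*}$ of $\gamma$. By (B), they all meet the region $|x|\le\rho/2$ of a visible chart with reference time $\omega_\gamma$ and depth at most $C_1N$. By Proposition \ref{Count}, the group has at most $CN$ members.

The number of neckpinches is therefore at most $CVe^{CV}$. Together with Lemma \ref{Times}, this proves Theorem \ref{Main}. \qed

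\medskip

\textsc{Remark. }The volume enters the exponent only as a bound for the length of a tube. Suppose that every pinching worldline, at time $\omega_\gamma-s_*$, is within distance $\ell\sqrt{s_*}$ of a point that is not cylindrical for $\omega_\gamma$, where $\ell\ge1$. Then the same proof bounds the number of singular times by $CVe^{C\ell}$. This holds on any closed orientable three-manifold without an $\RP^3$ summand.

\section{Failure of the bound on $S^2\times S^1$}\label{Failure}

We prove Theorem \ref{Example} by prescribing, to first order, the time at which each cross-section of a closed tube would collapse. The metrics below become normalized after a fixed rescaling, which we suppress.

\subsection{Initial data}

Let $x\in\R/2\pi\mathbb Z$. Choose a trigonometric polynomial $G$ that has $k$ strict local minima in $(-1,1)$, with $k$ different values. Let $f$ be the trigonometric polynomial with $e^{\pd_x^2}f=G$. For a large integer $n$, put $\eta=e^{-n^2}$ and take the initial metric
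\[
dx^2+2\bigl(1+\eta f(x)\bigr)\hat g.
\]
These metrics converge smoothly to $g_0$ as $n\to\infty$. Below, $o(1)$ refers to this limit.

Solve the Ricci--DeTurck flow around $dx^2+2(1-t)\hat g$ along each horizontal line in a fixed complex strip. The linearized solution is $2\eta(e^{t\pd_x^2}f)\hat g$. Applying the Schauder estimate in each of $n$ steps bounds the error at time $1-e^{-n}$ by $e^{Cn}\eta^2$. We thus obtain a tame chart on $\Omega(3)$, with depth $n$ and reference time $1$, in which
\[
U_n=(Z,0,0)+O(\eta^{3/2}),\qquad Z=\eta e^n\bigl(G+o(1)\bigr).
\]

Now compare with the zero orbit, noting that $\tau_n\le\eta^{3/2}$. Lemma \ref{Compare} gives $v_j=\eta e^j(G+o(1))$ on $\Omega(2)$ for as long as $\eta e^j\sup_{\Omega(3)}|G|\le\delta/2$. At the last such step, $1-t$ is comparable to $\eta$. Every point with $|x|\le1$ is then the center of an $o(1)$-neck, and \eqref{Curv} shows that
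\begin{equation}\label{Life}
R^{-1}=1-t+\eta\bigl(G(x)+o(1)\bigr).
\end{equation}

\subsection{Pinching times}

The flow is rotationally symmetric, by uniqueness. Write it as $ds^2+\psi^2\hat g$, so that
\[
\psi_t=\psi_{ss}-\frac{1-\psi_s^2}{\psi}.
\]
Let $x_0$ be one of the chosen minima. Choose a closed interval about $x_0$ in $(-1,1)$ on which $G\ge G(x_0)$, with $G\ge G(x_0)+2a$ at both ends. Here $a>0$ may be taken as small as we like. Put $t(\sigma)=1+\eta(G(x_0)+\sigma)$.

By \eqref{Life} and Lemma \ref{Necks}(a), the region over this interval survives until $t(-a/10)$. At that time, the sphere over $x_0$ has $\psi^2\le\eta a/4$. The two boundary spheres survive until $t(a)$, and they have $\psi^2\ge\eta a$ throughout.

Suppose there were no singular time in $[t(-a),t(a)]$. Then the whole region would stay smooth until $t(a)$. At an interior minimum of $\psi$, the sectional curvatures of the tangential and radial planes are $\psi^{-2}$ and $-\psi_{ss}/\psi$. The Hamilton--Ivey estimate gives $\psi\psi_{ss}=o(1)$ there, and hence
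\[
(\psi^2)_t=2\psi\psi_{ss}-2\le-1 .
\]
So the minimum stays in the interior and reaches zero before $t(a)$, which is a contradiction.

There is therefore a singular time within $\eta a$ of $1+\eta G(x_0)$. For small $a$, the $k$ minima give $k$ different singular times. This proves Theorem \ref{Example}. \qed

\end{document}
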